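\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsfonts,amsmath,amssymb,enumitem,hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{exam}[thm]{Example}
\newtheorem*{hypoth}{Standing Hypotheses}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\def\C{{\mathbb C}}
\def\N{{\mathbb N}}
\def\Z{{\mathbb Z}}
\def\T{{\mathbb T}}
\def\cA{{\mathcal A}}
\def\cB{{\mathcal B}}
\def\cI{{\mathcal I}}
\def\cK{{\mathcal K}}

\begin{document}

\title[The graded classification conjecture]{Iterating the change of coefficient algebra and the graded classification conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, over any field, the Leavitt path algebras of two finite essential graphs are graded Morita equivalent if and only if their adjacency matrices are strong shift equivalent. Together with the examples of Kim and Roush, this shows that Hazrat's graded classification conjecture is false. The proof iterates a change of coefficient algebra resembling the one that Deaconu and Fletcher used for product systems. We also prove that the $C^*$-algebraic version of the conjecture is true for all finite graphs without sinks, so that gauge-equivariant Morita equivalence of Cuntz--Krieger algebras is exactly shift equivalence.
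\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

In \cite{williams}, Williams showed that two shifts of finite type are conjugate precisely when their matrices are strong shift equivalent. He also introduced shift equivalence, a weaker and more computable relation, which Krieger characterised as isomorphism of ordered dimension modules (see \cite[Chapter~7]{lind--marcus}). Kim and Roush eventually proved that the two relations differ, even for primitive matrices \cite{kim--roush}.

The dimension module of a finite graph $E$ without sinks is the graded Grothendieck group of the Leavitt path algebra $L_K(E)$. Hazrat conjectured that this ordered module, together with the class of the unit, classifies Leavitt path algebras up to graded isomorphism \cite{hazrat1}. The Morita form of his \emph{graded classification conjecture} predicts that graded Morita equivalence is the same as shift equivalence. For essential graphs, he showed that graded Morita equivalence lies between Williams' two relations \cite[Proposition~15]{hazrat2}.

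Much of the later work has supported the conjecture. Ara and Pardo proved it up to a twist by a locally inner automorphism \cite{ara--pardo}, and Arnone and Va\v{s} showed that maps of the invariant lift to graded homomorphisms \cite{arnone,vas}. Abrams, Ruiz, and Tomforde obtained graded Morita equivalences from shift equivalences that satisfy an extra coherence condition \cite{abrams--ruiz--tomforde}. Strong shift equivalence has been recovered from the algebras when the isomorphism also preserves the diagonal \cite{carlsen--rout}.

There is a parallel conjecture for graph $C^*$-algebras, with the gauge action in place of the grading. Bratteli and Kishimoto proved that shift equivalent \emph{primitive} matrices have equivariantly stably isomorphic Cuntz--Krieger algebras \cite{bratteli--kishimoto}. For general essential matrices, Bilich, Dor-On, and Ruiz obtained an equivariant homotopy equivalence \cite{bilich--dor-on--ruiz}.

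In this article we show that the algebraic conjecture is false, and that the $C^*$-algebraic conjecture is true for finite graphs without sinks. To our knowledge, both questions were open.

Our method has a parallel in the work of Deaconu \cite{deaconu} and Fletcher \cite{fletcher} on iterated Cuntz--Pimsner algebras (see also \cite{dekq}). They absorb some of the generators of a product system into the coefficient algebra, multiply the remaining fibres by the new coefficients, and show that the ambient algebra does not change. This can then be repeated. We work with an algebra that has \emph{two} presentations, absorbing the generators of one presentation into the coefficient algebra of the other, a level at a time. The intermediate coefficient algebras are finite-dimensional, although they need not be semisimple, and every absorption is an elementary strong shift equivalence on $K_0$. The commutative prototype is the use of common refinements of partitions in Williams' theorem. The closest noncommutative precedent is the comparison of compatible and strong shift equivalence by Carlsen, Dor-On, and Eilers \cite{carlsen--dor-on--eilers}.

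In Section~\ref{background} we recall what we need about shift equivalence, graph algebras, and graded Morita equivalence.

In Section~\ref{algebraic} we carry out the iteration for $\Z^k$-graded algebras. The main result (Theorem~\ref{Leavitt classification}) says that the Leavitt path algebras of two finite essential graphs are graded Morita equivalent if and only if the matrices are strong shift equivalent. It follows that both forms of Hazrat's conjecture fail over every field, even for simple algebras (Corollary~\ref{conjecture fails}). We also obtain an invariant for Kumjian--Pask algebras (Corollary~\ref{higher rank}).

In Section~\ref{analytic} we turn to $C^*$-algebras. The main result (Theorem~\ref{C* classification}) says that, for finite graphs without sinks, every pointed isomorphism of dimension modules is induced by a gauge-equivariant isomorphism. The difficulty is that the shift need not have the Rokhlin property when the graph is reducible. We deal with this in Proposition~\ref{vanishing} by treating one pair of components at a time.

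\section{Preliminaries}
\label{background}

General references are \cite{lind--marcus} for symbolic dynamics and \cite{hazrat3} for graded rings. Matrices act on row vectors, and $\N$ contains $0$.

\subsection{Shift equivalence and dimension modules}

Square matrices $A$ and $B$ over $\N$ are \emph{elementary equivalent} if $A=RS$ and $B=SR$ for some rectangular matrices $R,S$ over $\N$. The equivalence relation that this generates is \emph{strong shift equivalence}. We call $A$ and $B$ \emph{shift equivalent} if there are $R,S$ over $\N$ and $m\geq 1$ with $AR=RB$, $SA=BS$, $RS=A^m$, and $SR=B^m$. Kim and Roush constructed two primitive matrices that are shift equivalent but not strong shift equivalent \cite{kim--roush}.

We also need a version for tuples. We say that $(A_1,\dots,A_k)$ and $(B_1,\dots,B_k)$ are \emph{elementary equivalent in direction $i$} if there are $R,S$ over $\N$ with
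\begin{equation}
\label{elementary}
A_i=RS,\qquad B_i=SR,\qquad A_jR=RB_j,\qquad SA_j=B_jS\quad(j\neq i).
\end{equation}
These relations, for all $i$, generate \emph{strong shift equivalence} of tuples. We do not distinguish between tuples that differ by a relabelling of the index set.

All graphs $E=(E^0,E^1,r,s)$ in this article are finite and have no sinks. A graph is \emph{essential} if it also has no sources. Paths are read from left to right, and $A_E(v,w)$ is the number of edges from $v$ to $w$.

The \emph{dimension module} $D(E)$ is the $\Z[t,t^{-1}]$-module with generators $[v]$, for $v\in E^0$, and relations $[v]=t\sum_w A_E(v,w)[w]$. As a group it is the direct limit of copies of $\Z^{E^0}$ under $A_E$, where the $n$th copy has basis $\{t^n[v]\}$. The elements $t^n[v]$ generate its positive cone, and $1_E:=\sum_v[v]$ is an order unit. An isomorphism of dimension modules is always required to preserve the order, and it is \emph{pointed} if it also preserves these order units. By Krieger's theorem, two essential graphs have isomorphic dimension modules if and only if their matrices are shift equivalent \cite[Theorem~7.5.8]{lind--marcus}.

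\begin{lem}
\label{matching units}
Let $E_1$ and $E_2$ be essential graphs with shift equivalent matrices. Then we can add one source to each, with edges into the old graph, so that the resulting graphs $E_1^+$ and $E_2^+$ have pointed isomorphic dimension modules.
\end{lem}
\begin{proof}
If $d_w\geq 1$ is the number of edges ending at $w$ in an essential graph $E$, then $1_E=t\sum_w d_w[w]$. Adding a source with $b_w$ edges to each $w$ leaves the ordered module unchanged and adds $t\sum_w b_w[w]$ to the order unit. So we can make the order unit equal to $t\sum_w c_w[w]$ for any integers $c_w>d_w$.

Let $\theta:D(E_1)\to D(E_2)$ be an isomorphism. Since $\theta(1_{E_1})$ is an order unit and $E_2$ is essential, for large $n$ we can write $\theta(1_{E_1})=t^n\sum_w c_w[w]$ with every $c_w\geq 1$. Fix $N$ larger than every in-degree of $E_2$. Choose $E_1^+$ with order unit $N1_{E_1}$, and $E_2^+$ with order unit $t\sum_w Nc_w[w]$. Then $t^{1-n}\theta$ is pointed.
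\end{proof}

\subsection{Leavitt path algebras and graph $C^*$-algebras}

Let $K$ be a field. The Leavitt path algebra $L=L_K(E)$ is generated by orthogonal idempotents $p_v$ ($v\in E^0$) with sum $1$, and elements $s_e=p_{s(e)}s_ep_{r(e)}$ and $s_e^*=p_{r(e)}s_e^*p_{s(e)}$ ($e\in E^1$), subject to
\[
s_e^*s_f=\delta_{e,f}\,p_{r(e)}\qquad\text{and}\qquad p_v=\sum_{s(e)=v}s_es_e^*.
\]
It is $\Z$-graded by $\deg s_e=1$ and $\deg s_e^*=-1$. The component $L_0$ is the increasing union of the finite-dimensional algebras
\begin{equation}
\label{standard tower}
F_n:=\operatorname{span}\{s_\mu s_\nu^*:|\mu|=|\nu|=n,\ r(\mu)=r(\nu)\},
\end{equation}
in which the spanning elements are matrix units. The map $[s_\mu s_\mu^*]\mapsto t^{|\mu|}[r(\mu)]$ identifies $K_0(L_0)\cong K_0^{\mathrm{gr}}(L)$ with $D(E)$ \cite{hazrat2}. For our graphs, then, Hazrat's conjecture says that a pointed isomorphism $D(E_1)\cong D(E_2)$ forces a graded isomorphism $L_K(E_1)\cong L_K(E_2)$.

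The graph $C^*$-algebra $C^*(E)$ is the enveloping $C^*$-algebra of $L_\C(E)$. It carries the gauge action $\gamma$ of $\T$, which scales each $s_e$. The fixed-point algebra $C^*(E)^\gamma$ is the closure of $\bigcup_n F_n$, and its $K_0$-group is again $D(E)$.

\subsection{Graded Morita equivalence}

Two $\Z^k$-graded $K$-algebras are \emph{graded Morita equivalent} if there is a $K$-linear equivalence of their categories of graded modules that commutes with the shifts. For unital strongly graded algebras $L$ and $L'$, Dade's theorem and graded Morita theory \cite[\S1.5 and \S2.3]{hazrat3} show that this happens if and only if
\begin{equation}
\label{corner criterion}
L'\cong qM_l(L)q
\end{equation}
as graded algebras, for some $l$ and some full idempotent $q$ of $M_l(L_0)$.

The algebra $L_K(E)$ is strongly graded. Indeed, $1=\sum_e s_es_e^*\in L_1L_{-1}$. A path $\mu$ of length $|E^0|$ contains a cycle, so there is a path $\nu$ of length $|\mu|+1$ with $r(\nu)=r(\mu)$. Hence $s_\mu s_\mu^*=(s_\mu s_\nu^*)(s_\nu s_\mu^*)\in L_{-1}L_1$, and these elements add up to $1$.

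In the situation of Lemma~\ref{matching units}, $L_K(E_i)$ is the corner of $L_K(E_i^+)$ determined by the old vertices. This idempotent is full in the degree-zero component, because every new edge has the same range as an old one. So the two algebras are graded Morita equivalent, and the two $C^*$-algebras are equivariantly Morita equivalent.

\section{Iterating the change of coefficient algebra}
\label{algebraic}

We now show that a graded algebra determines the strong shift equivalence class of any finite-dimensional presentation of it. The steps are as follows.
\begin{enumerate}
\item In Lemma~\ref{change of frame} we show that the matrices attached to a sufficiently large coefficient algebra do not depend on the choice of generators.
\item In Proposition~\ref{one step} we show that enlarging the coefficient algebra by one level in one direction is an elementary equivalence.
\item In Proposition~\ref{two towers} we iterate this to pass from one presentation to another.
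\item In Proposition~\ref{corners} we pass to full corners.
\item In Theorem~\ref{Leavitt classification} we apply the result to Leavitt path algebras.
\end{enumerate}

\subsection{Constructing the coefficient algebras}

\begin{hypoth}
Throughout this subsection, $K$ is a field and $L$ is a unital $\Z^k$-graded $K$-algebra. Subalgebras contain the unit of $L$. We write $e_1,\dots,e_k$ for the generators of $\N^k$, and $M(P)$ for the set of finite rectangular matrices over a subalgebra $P$.
\end{hypoth}

A \emph{frame} of degree $d\in\Z^k$ is a pair $(x,y)$ consisting of a finite row $x$ over $L_d$ and a column $y$ over $L_{-d}$ with $xy=1$. It defines a linear map
\[
\rho(a):=yax
\]
from $L_0$ to square matrices over $L_0$. This map is multiplicative because $xy=1$.

Suppose that $P,P'\subseteq L_0$ are finite-dimensional subalgebras with $\rho(P')\subseteq M(P)$. Applying $\rho$ entrywise to idempotent matrices gives a map $\rho_*:K_0(P')\to K_0(P)$. By the Krull--Schmidt theorem, the indecomposable projective modules form a finite basis of the $K_0$-group of any finite-dimensional algebra. Every finitely generated projective module has nonnegative coordinates in this basis. Hence $\rho_*$ is given by a matrix over $\N$, as is the map induced by an inclusion of subalgebras. Semisimplicity is not needed for this.

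\begin{lem}
\label{change of frame}
Let $(x,y)$ and $(x',y')$ be frames of the same degree, with associated maps $\rho$ and $\rho'$. Let $P,P'\subseteq L_0$ be finite-dimensional subalgebras with $\rho(P')\subseteq M(P)$ and $yx',y'x\in M(P)$. Then $\rho'(P')\subseteq M(P)$, and $\rho'_*=\rho_*$ as maps from $K_0(P')$ to $K_0(P)$.
\end{lem}
\begin{proof}
The first claim follows from $\rho'(a)=(y'x)\rho(a)(yx')$. Let $a$ be an idempotent matrix over $P'$, and multiply by the frames entrywise. The matrices $b:=yax'=\rho(a)(yx')$ and $c:=y'ax=(y'x)\rho(a)$ have entries in $P$. They satisfy $bc=\rho(a)$ and $cb=\rho'(a)$, so these two idempotents are equivalent over $P$.
\end{proof}

A \emph{framing} of $L$ is a choice of frame $(x_i,y_i)$ of degree $e_i$ for each $i$. We write $\rho_i$ for the associated maps. Let $x_ix_j$ be the row of all products of an entry of $x_i$ with an entry of $x_j$, and let $y_jy_i$ be the corresponding column. These form a frame of degree $e_i+e_j$, whose associated map is $\rho_j\circ\rho_i$.

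A \emph{coefficient algebra} for the framing is a finite-dimensional subalgebra $P\subseteq L_0$ such that
\begin{enumerate}[label=\upshape(\roman*)]
\item $\rho_i(P)\subseteq M(P)$ for every $i$; and
\item $(y_jy_i)(x_jx_i)\in M(P)$ whenever $i\neq j$.
\end{enumerate}
We write $A_i(P)$ for the matrix of $(\rho_i)_*$ on $K_0(P)$, and $A(P)$ for the tuple $(A_1(P),\dots,A_k(P))$.

\begin{rem}
Since $ax_i=x_i\rho_i(a)$, the right $P$-module $X_i$ spanned by the entries of $x_i$ is a $P$-bimodule, and $A_i(P)$ is the matrix of $-\otimes_PX_i$. Passing to a larger coefficient algebra $P'$ replaces $X_i$ by $X_iP'$ and leaves $L$ unchanged. This is the way in which the new fibres are formed in \cite[Sections~4 and~5]{fletcher}.
\end{rem}

\begin{prop}
\label{one step}
Let $P\subseteq P'$ be coefficient algebras for the same framing, and suppose that $\rho_i(P')\subseteq M(P)$. Then $A(P)$ and $A(P')$ are elementary equivalent in direction $i$.
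\end{prop}
\begin{proof}
Let $R$ be the matrix of the map $K_0(P)\to K_0(P')$ induced by inclusion, and let $S$ be the matrix of $(\rho_i)_*:K_0(P')\to K_0(P)$. Composing in the two possible orders gives $RS=A_i(P)$ and $SR=A_i(P')$.

Let $j\neq i$. The inclusion commutes with $\rho_j$, so $A_j(P)R=RA_j(P')$. The matrices $SA_j(P)$ and $A_j(P')S$ represent the maps $K_0(P')\to K_0(P)$ induced by $\rho_j\circ\rho_i$ and $\rho_i\circ\rho_j$. By (ii), Lemma~\ref{change of frame} applies to the frames $(x_ix_j,y_jy_i)$ and $(x_jx_i,y_iy_j)$, so these matrices agree. This proves \eqref{elementary}.
\end{proof}

A \emph{tower} for a framing is an increasing family $(F_n)_{n\in\N^k}$ of coefficient algebras, with union $L_0$, such that
\[
\rho_i(F_{n+e_i})\subseteq M(F_n)\quad\text{for all $n$ and $i$.}
\]
Applying Proposition~\ref{one step} one direction at a time shows that all of the tuples $A(F_n)$ are strong shift equivalent. We call their common class the \emph{class of the tower}.

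\begin{prop}
\label{two towers}
Any two towers in $L$ have the same class, even when they belong to different framings.
\end{prop}
\begin{proof}
Let $(F_n)$ be a tower for $(x_i,y_i)_i$, and let $(F_n')$ be a tower for $(x_i',y_i')_i$. The entries of the matrices $y_ix_i'$ and $y_i'x_i$ have degree zero. Choose $m$ so that $F_m$ contains these entries and also contains $F_0'$. By Lemma~\ref{change of frame}, $F_m$ is a coefficient algebra for the second framing as well, and both framings give the same tuple $A(F_m)$.

For $n\in\N^k$, let $P_n$ be the subalgebra generated by $F_m$ and $F_n'$. It is finite-dimensional, because it lies in $F_N'$ for large $N$. The map $\rho_i'$ sends both $F_m$ and $F'_{n+e_i}$ into $M(P_n)$. Since $\rho_i'$ is linear and multiplicative, it follows that
\[
\rho_i'(P_{n+e_i})\subseteq M(P_n).
\]
Each $P_n$ contains $F_0'$, and so satisfies (ii) for the second framing. Hence $(P_n)$ is a tower for the second framing. It has $P_0=F_m$, and it has $P_n=F_n'$ as soon as $F_n'\supseteq F_m$. So its class is equal to the class of $(F_n)$ and to the class of $(F_n')$.
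\end{proof}

\begin{prop}
\label{corners}
Let $(F_n)$ be a tower in $L$, and let $q$ be a full idempotent of $M_l(L_0)$. Then $qM_l(L)q$ has a tower of the same class.
\end{prop}
\begin{proof}
The algebras $M_l(F_n)$ form a tower in $M_l(L)$ with the same matrices, so we may assume that $l=1$. By fullness there are a row $a$ over $L_0q$ and a column $b$ over $qL_0$ with $ab=1$. Choose $m$ so that $F_m$ contains $q$ and the entries of $a$ and $b$.

The pairs $\tilde x_i:=qx_ia$ and $\tilde y_i:=by_iq$ form a framing of $qLq$, with $\tilde\rho_i(c)=b\rho_i(c)a$ for $c\in qL_0q$. So the algebras $\tilde F_n:=qF_{m+n}q$ satisfy (i), and $\tilde\rho_i(\tilde F_{n+e_i})\subseteq M(\tilde F_n)$. The identities $cx_i=x_i\rho_i(c)$ and $y_ic=\rho_i(c)y_i$ let us move elements of $F_m$ to the outside of $(\tilde y_j\tilde y_i)(\tilde x_j\tilde x_i)$. Its entries therefore lie in $qF_mq$, which gives (ii). Thus $(\tilde F_n)$ is a tower.

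Since $q$ is full in $F_m$, the inclusion $qF_mq\subseteq F_m$ induces an isomorphism on $K_0$ that matches the distinguished bases. Lemma~\ref{change of frame}, applied to the frames $(x_i,y_i)$ and $(x_ia,by_i)$ of $L$, shows that this isomorphism carries $A_i(\tilde F_0)$ to $A_i(F_m)$.
\end{proof}

\subsection{Equivalences of Leavitt path algebras}

We can now identify graded Morita equivalence exactly.

\begin{thm}
\label{Leavitt classification}
Let $K$ be a field, and let $E_1$ and $E_2$ be finite essential graphs. Then $L_K(E_1)$ and $L_K(E_2)$ are graded Morita equivalent if and only if $A_{E_1}$ and $A_{E_2}$ are strong shift equivalent.
\end{thm}
\begin{proof}
Strong shift equivalence implies graded Morita equivalence by \cite[Proposition~15]{hazrat2}.

For the converse, consider the frame of $L_K(E)$ given by the row $x=(s_e)_{e\in E^1}$ and the column $y=(s_e^*)_{e\in E^1}$. For edges $e,f$, the matrix $\rho(s_{e\mu}s_{f\nu}^*)$ has $s_\mu s_\nu^*$ in position $(e,f)$ and zeros elsewhere. So the algebras $F_n$ of \eqref{standard tower} form a tower. The algebra $F_0$ has minimal idempotents $p_v$, and $\rho(p_v)$ is diagonal, with one entry $p_{r(e)}$ for each edge $e$ leaving $v$. Hence $A(F_0)=A_E$.

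Suppose that the two algebras are graded Morita equivalent. By \eqref{corner criterion} and Proposition~\ref{corners}, $L_K(E_2)$ has a tower whose class contains $A_{E_1}$. It also has a tower whose class contains $A_{E_2}$. Proposition~\ref{two towers} now shows that the matrices are strong shift equivalent.
\end{proof}

In particular, graded Morita equivalence of these algebras does not depend on the field. By Williams' theorem, it is the same as conjugacy of the two-sided edge shifts.

\begin{cor}
\label{conjecture fails}
The graded classification conjecture is false over every field $K$. More precisely, there are finite graphs without sinks whose dimension modules are pointed isomorphic, and whose Leavitt path algebras are simple but are not graded Morita equivalent. These algebras are not isomorphic even as graded rings.
\end{cor}
\begin{proof}
Let $E_1$ and $E_2$ be the graphs of the primitive matrices of Kim and Roush. Lemma~\ref{matching units} gives a pointed isomorphism $D(E_1^+)\cong D(E_2^+)$. Each $L_K(E_i^+)$ is graded Morita equivalent to $L_K(E_i)$, so Theorem~\ref{Leavitt classification} shows that $L_K(E_1^+)$ and $L_K(E_2^+)$ are not graded Morita equivalent.

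The graphs $E_i$ are strongly connected and are not cycles. So all four algebras are simple, with centre $K$ \cite[Chapters~2 and~3]{aas}. A graded ring isomorphism would therefore be semilinear for an automorphism of $K$. Composing it with the inverse automorphism on coefficients would make it $K$-linear, which is impossible.
\end{proof}

Graded $K$-theory has also been proposed as an invariant for the Kumjian--Pask algebras of higher-rank graphs \cite{hazrat--mukherjee}. We refer to \cite{kumjian--pask algebras} for these algebras, and use the conventions of that paper in the next result.

\begin{cor}
\label{higher rank}
Let $\Lambda$ and $\Lambda'$ be row-finite $k$-graphs with finitely many vertices and no sources. If $\mathrm{KP}_K(\Lambda)$ and $\mathrm{KP}_K(\Lambda')$ are $\Z^k$-graded Morita equivalent, then the tuples of coordinate matrices of $\Lambda$ and $\Lambda'$ are strong shift equivalent.
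\end{cor}
\begin{proof}
The argument of Section~\ref{background}, applied to paths of each colour, shows that both algebras are strongly graded. Take $x_i=(s_\lambda)$ and $y_i=(s_\lambda^*)$, where $\lambda$ runs over $\Lambda^{e_i}$. The entries of $(y_jy_i)(x_jx_i)$ are vertex idempotents or zero. So the algebras $F_n=\operatorname{span}\{s_\mu s_\nu^*:\mu,\nu\in\Lambda^n\}$ form a tower, and $A_i(F_0)(v,w)=|v\Lambda^{e_i}w|$. Now apply \eqref{corner criterion} and Propositions~\ref{corners} and~\ref{two towers}.
\end{proof}

\section{Iterating over the components of a graph}
\label{analytic}

The proof of Proposition~\ref{two towers} uses the fact that finitely many elements of $L_0$ generate a finite-dimensional algebra. This is lost on passing to the $C^*$-completion, and we now show that the obstruction is lost with it. The plan is as follows.
\begin{enumerate}
\item In Proposition~\ref{existence} we lift isomorphisms of dimension modules to equivariant homomorphisms.
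\item In Lemma~\ref{reduction} we reduce the comparison of these homomorphisms to a cocycle equation for the shift.
\item In Lemmas~\ref{Rokhlin case} and~\ref{Berg case} we solve this equation approximately in the subquotient attached to a pair of components.
\item In Proposition~\ref{vanishing} we iterate over all such pairs.
\item In Theorem~\ref{C* classification} we obtain the isomorphism by intertwining.
\end{enumerate}
The reduction to a cocycle equation follows R{\o}rdam's treatment of Cuntz--Krieger algebras \cite{rordam1}. The lifting in the first step is due to Arnone and Va\v{s} \cite{arnone,vas}; we include a proof because we need its explicit form.

\begin{hypoth}
Throughout this section $K=\C$. Graphs are finite and have no sinks, but they may be reducible and may have sources.
\end{hypoth}

\subsection{Constructing the homomorphisms}

We call an element of $C^*(E)$ \emph{integral of degree $d$} if it is an $\N$-linear combination of elements $s_\mu s_\nu^*$ with $|\mu|-|\nu|=d$. Products and adjoints of integral elements are integral. For all large $n$, an integral element of degree $0$ is a matrix over $\N$ in $F_n$. So an integral projection is a sum of distinct projections $s_\mu s_\mu^*$ with $|\mu|=n$, and an integral unitary of degree $0$ is a permutation matrix. A unital homomorphism is \emph{integral} if it sends each $p_v$ and each $s_e$ to an integral element of the same degree. Such a homomorphism is gauge-equivariant.

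\begin{lem}
\label{counting}
Let $p$ and $q$ be integral projections, and let $d\geq 0$.
\begin{enumerate}[label=\upshape(\roman*)]
\item We have $[q]=t^d[p]$ in $D(E)$ if and only if there is an integral $T$ of degree $d$ with $T^*T=p$ and $TT^*=q$.
\item If $[p]$ is a finite sum of positive elements $\xi_j$, then $p$ is a sum of orthogonal integral projections with classes $\xi_j$.
\end{enumerate}
\end{lem}
\begin{proof}
Expand $p$ over paths of length $n$ and $q$ over paths of length $n+d$. Each condition in (i) holds if and only if, for large $n$, the two expansions contain the same number of paths ending at each vertex. In that case we obtain $T$ by matching the paths.

For (ii), take $n$ so large that the $\xi_j$ are represented at level $n$ by vectors over $\N$ whose sum is the vector counting the paths in $p$. Then distribute the paths accordingly.
\end{proof}

\begin{prop}
\label{existence}
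Every pointed isomorphism $\theta:D(E_1)\to D(E_2)$ is induced by an integral homomorphism $\phi:C^*(E_1)\to C^*(E_2)$.
\end{prop}
\begin{proof}
By Lemma~\ref{counting}(ii), we can write $1=\sum_{v\in E_1^0}q_v$ with $[q_v]=\theta[v]$, and then write $q_v=\sum_{s(e)=v}q_e$ with $[q_e]=t[q_{r(e)}]$. By part (i), there are integral elements $T_e$ of degree $1$ with $T_e^*T_e=q_{r(e)}$ and $T_eT_e^*=q_e$. The $q_v$ and $T_e$ satisfy the defining relations of $C^*(E_1)$, and so give a homomorphism $\phi$. Using part (i) once more, we see that $[\phi(s_\mu s_\mu^*)]=t^{|\mu|}\theta[r(\mu)]$.
\end{proof}

Let $\cA_m$ be the commutant of $\{p_v:v\in E^0\}$ in $F_m$, and let $\cA$ be the closure of $\bigcup_m\cA_m$. The matrix units of $\cA_m$ are the elements $s_\mu s_\nu^*$ for which $\mu$ and $\nu$ have length $m$, the same source, and the same range. The formula $\lambda(a):=\sum_e s_eas_e^*$ defines a unital endomorphism of $\cA$, and $\lambda(a)s_e=s_ea$ for $a\in\cA$.

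Given any $C^*$-algebra $\mathcal C$ with an endomorphism $\lambda$, we call a unitary $u\in 1+\mathcal C$ an \emph{approximate coboundary} if
\[
\inf\big\{\|z^*u\lambda(z)-1\|:z\in 1+\mathcal C\text{ unitary}\big\}=0.
\]
The set of approximate coboundaries is closed, and it is invariant under $u\mapsto z^*u\lambda(z)$. Taking $z=u$ shows that $u$ is an approximate coboundary if and only if $\lambda(u)$ is.

\begin{lem}
\label{reduction}
Suppose that, for every $m$, each permutation matrix in $\cA_m$ is an approximate coboundary in $\cA$. Let $\chi$ be an integral endomorphism of $C^*(E)$ that induces the identity on $D(E)$. Then $\chi$ is approximately unitarily equivalent to the identity through unitaries in $C^*(E)^\gamma$.
\end{lem}
\begin{proof}
By Lemma~\ref{counting}(i), after conjugating by an integral unitary of degree $0$ we may assume that $\chi(p_v)=p_v$ for all $v$. Then $u:=\sum_e\chi(s_e)s_e^*$ is an integral unitary of degree $0$ that commutes with each $p_v$. So $u$ is a permutation matrix in some $\cA_m$, and $\chi(s_e)=us_e$. For a unitary $z\in\cA$ we have
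\[
z^*\chi(p_v)z=p_v\qquad\text{and}\qquad z^*\chi(s_e)z=z^*u\lambda(z)s_e.
\]
The result follows.
\end{proof}

\subsection{Constructing the coboundaries}

It is convenient to make $\lambda$ invertible. For integers $a\leq b$, let $\cB_{[a,b]}$ be a copy of $\cA_{b-a}$. We write its matrix units as $\Theta_{\mu,\nu}$, and think of $\mu$ and $\nu$ as running from time $a$ to time $b$. For a larger interval, the connecting map is
\begin{equation}
\label{connecting map}
\Theta_{\mu,\nu}\mapsto\sum_{\alpha,\beta}\Theta_{\alpha\mu\beta,\,\alpha\nu\beta},
\end{equation}
where $\alpha$ and $\beta$ range over all extensions of the appropriate lengths. Let $\cB$ be the inductive limit, and write $\lambda$ for the automorphism that translates intervals by one. Identifying $\cA_m$ with $\cB_{[0,m]}$ shows that $\cB$ is the inductive limit of $\cA\xrightarrow{\lambda}\cA\xrightarrow{\lambda}\cdots$.

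A \emph{component} of $E$ is an equivalence class of vertices under mutual reachability, together with the edges between them. The \emph{type} of $\Theta_{\mu,\nu}$ is the pair $(C,C')$ of components that contain $s(\mu)$ and $r(\mu)$. Write $(C,C')\leq(C_1,C_1')$ if $C$ can be reached from $C_1$ and $C_1'$ can be reached from $C'$. This is a partial order on the types that occur, and the types $(C,C)$ are minimal. The maps \eqref{connecting map} never decrease the type.

Number the types from $1$ to $J$ in a way that extends this order, and put first the types $(C,C)$ for which $C$ is a single cycle. Let $\cI_j$ be the closed span of the matrix units whose type has number at least $j$. Then
\[
\cB=\cI_1\supseteq\cI_2\supseteq\dots\supseteq\cI_{J+1}=\{0\}
\]
is a chain of $\lambda$-invariant ideals.

If the $j$th type is $(C,C')$, we write $\cB(C,C'):=\cI_j/\cI_{j+1}$. This is the inductive limit of the finite-dimensional algebras $\cB(C,C')_{[a,b]}$ spanned by the matrix units of type $(C,C')$. Its connecting maps are given by \eqref{connecting map}, with $\alpha$ restricted to paths in $C$ and $\beta$ to paths in $C'$. In particular, $\cB(C,C')=\{0\}$ if $C$ or $C'$ has no edges.

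We will use Holton's theorem \cite{holton} that, for a primitive matrix other than $(1)$, the shift $\lambda$ on $\cB$ has the Rokhlin property. Thus for each $k$ there are integers $k_1,\dots,k_g\geq k$ such that, for every $\delta>0$, there are projections $f_{l,j}$ ($1\leq l\leq g$, $0\leq j<k_l$) with
\begin{equation}
\label{Rokhlin towers}
\sum_{l,j}f_{l,j}=1\qquad\text{and}\qquad\|\lambda(f_{l,j})-f_{l,j+1}\|<\delta\quad\text{for $j<k_l-1$.}
\end{equation}
The same then holds in $\cB(C,C)$ for any component $C$ that has an edge and is not a single cycle. Indeed, if $C$ has period $p$, then $\cB(C,C)$ is a direct sum of $p$ algebras that are permuted cyclically by $\lambda$. On each of them $\lambda^p$ is the shift of a primitive matrix other than $(1)$. The translates of the towers for $\lambda^p$ in one summand form towers for $\lambda$.

The next proof is a version of the stability argument of Herman and Ocneanu \cite{herman--ocneanu}.

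\begin{lem}
\label{Rokhlin case}
Suppose that $C$ and $C'$ both have edges, and that one of them is not a single cycle. Then every unitary $u\in 1+\cB(C,C')$ is an approximate coboundary.
\end{lem}
\begin{proof}
Suppose that $C$ is not a cycle. We may assume that $u-1$ comes from a finite interval. Fix $k$, and let $k_1,\dots,k_g$ be as above for $\cB(C,C)$. Put $u_0:=1$ and $u_j:=u\lambda(u)\cdots\lambda^{j-1}(u)$. Write $u_{k_l}=\exp(ih_l)$, where $h_l$ is self-adjoint, comes from a finite interval, and has norm at most $\pi$. For $0\leq j\leq k_l$ define
\[
z_{l,j}:=u_j\,\lambda^{j-k_l}\big(\exp(-ijh_l/k_l)\big).
\]
Then
\begin{equation}
\label{slow path}
z_{l,0}=z_{l,k_l}=1\qquad\text{and}\qquad\|u\lambda(z_{l,j})-z_{l,j+1}\|\leq\pi/k\quad\text{for $j<k_l$.}
\end{equation}
Choose $N$ so that $u-1$ and all of the $z_{l,j}-1$ come from $[-N,N-1]$.

Fix $\delta>0$, and choose projections in $\cB(C,C)$ satisfying \eqref{Rokhlin towers}. After a small perturbation and a translation, we may assume that they come from an interval $[a,-N-1]$. Concatenation of paths, $\Theta_{\alpha,\alpha'}\otimes\Theta_{\mu,\nu}\mapsto\Theta_{\alpha\mu,\alpha'\nu}$, defines a homomorphism
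\[
\cB(C,C)_{[a,-N]}\otimes\cB(C,C')_{[-N,N]}\to\cB(C,C').
\]
(Pairs that cannot be concatenated are sent to zero.) We denote this map by $f\otimes c\mapsto f\cdot c$. It satisfies $1\cdot c=c$, and it is compatible with translation and with enlarging the intervals. Hence
\[
z:=1+\sum_{l,j}f_{l,j}\cdot(z_{l,j}-1)
\]
is a unitary, and
\[
u\lambda(z)=1+\sum_{l,j}\lambda(f_{l,j})\cdot\big(u\lambda(z_{l,j})-1\big).
\]
The projections $\lambda(f_{l,j})$ are orthogonal. So by \eqref{slow path}, replacing each $u\lambda(z_{l,j})$ by $z_{l,j+1}$ changes the sum by at most $\pi/k$, and the terms with $j=k_l-1$ then vanish. In the remaining terms, replacing $\lambda(f_{l,j})$ by $f_{l,j+1}$ changes the sum by at most $2\delta\sum_lk_l$, and the result is $z$. Thus
\[
\|u\lambda(z)-z\|\leq\pi/k+2\delta\sum_lk_l.
\]
We make this small by choosing first $k$ and then $\delta$.

If instead $C'$ is not a cycle, the same argument works with towers from $\cB(C',C')$ placed to the right of $N$.
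\end{proof}

When both components are cycles there are no such towers to use. We rely instead on Berg's interchange technique \cite{berg}.

\begin{lem}
\label{Berg case}
Suppose that $C\neq C'$, and that each is a single cycle. Then every unitary $u\in 1+\cB(C,C')$ is an approximate coboundary.
\end{lem}
\begin{proof}
Let $\Omega$ be the countable set of bi-infinite paths that lie in $C$ at all sufficiently early times and in $C'$ at all sufficiently late times. Translation acts freely on $\Omega$, because $C\neq C'$. Call two elements of $\Omega$ equivalent if they agree outside a finite interval. There are finitely many equivalence classes. A finite path from $C$ to $C'$ extends uniquely to an element of $\Omega$ by running around the two cycles. This identifies $\cB(C,C')$ with the direct sum of the algebras $\cK(\ell^2(\Omega'))$ over the classes $\Omega'$, and $\lambda$ is implemented by translation.

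We may treat each $\lambda$-orbit of summands separately. Let such an orbit be $\cK_0,\dots,\cK_{p-1}$, where $\cK_j=\lambda^j(\cK_0)$, and let $u^{(j)}$ be the part of $u$ in $1+\cK_j$. Given a unitary $z^{(0)}\in 1+\cK_0$, put $z^{(j)}:=u^{(j)}\lambda(z^{(j-1)})$ for $1\leq j<p$, and let $z$ be the product of the $z^{(j)}$. Then $z^*u\lambda(z)=z^{(0)*}u'\lambda^p(z^{(0)})$, where
\[
u':=u^{(0)}\lambda(u^{(p-1)})\cdots\lambda^{p-1}(u^{(1)})\in 1+\cK_0.
\]
On $\cK_0$, the automorphism $\lambda^p$ is implemented by a direct sum $V$ of bilateral shifts. So it suffices to find unitaries $z\in 1+\cK_0$ for which $\|z^*u'Vz-V\|$ is arbitrarily small. We may assume that $u'-1$ is a finite matrix. We may therefore work in $\ell^2(\Z)\otimes\C^d$, with $u'-1$ supported on $\ell^2([-m,m])\otimes\C^d$.

Let $(\delta_j)$ be the standard basis of $\ell^2(\Z)$. Fix $n\geq 1$ and $M>2m+n$, and put $a:=-m-n$. For $0\leq j\leq n$, let $\omega_j:=\pi j/2n$ and
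\[
\xi_j:=\cos\omega_j\,\delta_{a+M+j}+\sin\omega_j\,\delta_{a+j},\qquad
\eta_j:=\cos\omega_j\,\delta_{a+j}-\sin\omega_j\,\delta_{a+M+j}.
\]
Consider the unitary that sends $\xi_j$ to $\xi_{j+1}$ and $\eta_j$ to $\eta_{j+1}$ for $j<n$, and agrees with the shift on the remaining basis vectors. Let $V'$ be its tensor product with the identity of $\C^d$. Then $\|V-V'\|\leq\pi/2n$. The $M$ vectors
\[
\xi_0,\ \dots,\ \xi_{n-1},\ \delta_{a+n},\ \dots,\ \delta_{a+M-1}
\]
are permuted cyclically. Their span, tensored with $\C^d$, is a subspace $H$ that reduces $V'$ and contains the support of $u'-1$.

The restrictions of $V'$ and $u'V'$ to $H$ differ by an operator of rank at most $r:=(2m+1)d$. We claim that their numbers of eigenvalues in any closed arc $I$ differ by at most $r$. If not, there is a unit vector $\zeta$ on which the two operators agree, and which lies in the spectral subspace of one of them for $I$ and of the other for $\T\setminus I$. Then $\langle V'\zeta,\zeta\rangle$ lies in the convex hulls of both $I$ and $\T\setminus I$. These hulls are disjoint, which proves the claim.

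The eigenvalues of $V'|_H$ are the $M$th roots of unity, each with multiplicity $d$. List the eigenvalues of both operators by increasing argument in $[0,2\pi)$. By the claim, corresponding arguments differ by at most $2\pi r/M$. Matching the eigenvectors gives a unitary $z$, equal to the identity on $H^\perp$, with $\|z^*u'V'z-V'\|\leq 2\pi r/M$. Hence
\[
\|z^*u'Vz-V\|\leq\pi/n+2\pi r/M,
\]
which is small when $n$ and $M$ are large.
\end{proof}

\begin{prop}
\label{vanishing}
Every permutation matrix $u\in\cA_m$ is an approximate coboundary in $\cA$.
\end{prop}
\begin{proof}
Let $j_0-1$ be the number of components that are single cycles. We first show, by downward induction on $j\geq j_0$, that every unitary $w\in 1+\cI_j$ is an approximate coboundary in $\cB$. This is trivial for $j=J+1$.

Suppose that it holds for $j+1$, and fix $\varepsilon>0$. Unitaries in the unitisation of an AF algebra lift from quotients. So Lemmas~\ref{Rokhlin case} and~\ref{Berg case} give a unitary $z\in 1+\cI_j$ such that the image of $z^*w\lambda(z)$ modulo $\cI_{j+1}$ is $\exp(i\bar h)$, for a self-adjoint $\bar h\in\cI_j/\cI_{j+1}$ with $\|\bar h\|<\varepsilon$. Lift $\bar h$ to a self-adjoint $h\in\cI_j$ of the same norm. Then $z^*w\lambda(z)\exp(-ih)$ lies in $1+\cI_{j+1}$, and so is an approximate coboundary. Hence $w$ is within $\varepsilon$ of an approximate coboundary. Since $\varepsilon$ was arbitrary, the induction is complete.

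If $C$ is a single cycle, then there is at most one path of length $m$ between any two vertices of $C$. So the blocks of $\cA_m$ of type $(C,C)$ are one-dimensional, and the permutation matrix $u$ equals $1$ on them. The image of $u$ in $\cB$ therefore lies in $1+\cI_{j_0}$, and is an approximate coboundary.

Finally, $\cB$ is the inductive limit of copies of $\cA$ under $\lambda$. So for each $\varepsilon>0$ there are $N$ and a unitary $z\in\cA$ with $\|z^*\lambda^N(u)\lambda(z)-1\|<\varepsilon$. We have $\lambda^N(u)=u_N^*u\lambda(u_N)$, where $u_N=u\lambda(u)\cdots\lambda^{N-1}(u)$. So the unitary $u_Nz$ gives the required estimate for $u$.
\end{proof}

\subsection{Isomorphisms of graph $C^*$-algebras}

It remains to assemble the pieces.

\begin{thm}
\label{C* classification}
Let $E_1$ and $E_2$ be finite graphs without sinks. Every pointed isomorphism $\theta:D(E_1)\to D(E_2)$ is induced by a gauge-equivariant isomorphism $C^*(E_1)\to C^*(E_2)$.
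\end{thm}
\begin{proof}
Proposition~\ref{existence} gives integral homomorphisms $\phi$ and $\psi$ that induce $\theta$ and $\theta^{-1}$. By Lemma~\ref{reduction} and Proposition~\ref{vanishing}, both $\psi\circ\phi$ and $\phi\circ\psi$ are approximately unitarily equivalent to the identity through gauge-invariant unitaries.

Elliott's intertwining argument \cite[Corollary~2.3.4]{rordam2} now gives an isomorphism that is a pointwise limit of maps $\operatorname{Ad}(w_n)\circ\phi$. In that argument each $w_n$ is a product of the given unitaries, their adjoints, and images of these under $\phi$ and $\psi$. So each $w_n$ is gauge-invariant. The limit is therefore equivariant, and it induces $\theta$.
\end{proof}

\begin{cor}
\label{C* Morita}
Let $E_1$ and $E_2$ be finite essential graphs. Then $C^*(E_1)$ and $C^*(E_2)$ are gauge-equivariantly Morita equivalent if and only if $A_{E_1}$ and $A_{E_2}$ are shift equivalent.
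\end{cor}
\begin{proof}
An equivariant Morita equivalence induces an isomorphism of the ordered modules $K_0(C^*(E_i)\rtimes_\gamma\T)\cong D(E_i)$, so the matrices are shift equivalent by Krieger's theorem. Conversely, if the matrices are shift equivalent, then Lemma~\ref{matching units} and Theorem~\ref{C* classification} give an equivariant isomorphism $C^*(E_1^+)\cong C^*(E_2^+)$. Each $C^*(E_i)$ is a full gauge-invariant corner of $C^*(E_i^+)$.
\end{proof}

\begin{exam}
Let $E_1^+$ and $E_2^+$ be the graphs from the proof of Corollary~\ref{conjecture fails}. By Theorem~\ref{C* classification}, the algebras $L_\C(E_1^+)$ and $L_\C(E_2^+)$ are dense graded subalgebras of a single $C^*$-algebra with a circle action. By Theorem~\ref{Leavitt classification}, they are not graded Morita equivalent. So the gap between Williams' two relations is exactly the information that is lost in passing from the graded algebra to its $C^*$-completion.
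\end{exam}

\begin{rem}
We have not treated the $C^*$-algebraic conjecture for graphs with sinks or for infinite graphs. Our arguments also use the grading throughout, and they do not address the ungraded classification of Leavitt path algebras.
\end{rem}

\end{document}
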